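\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\urdim}{\overline{\mathrm{rdim}}}
\newcommand{\lrdim}{\underline{\mathrm{rdim}}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\mathbf{d}}

\title[Rate distortion dimension and the index]
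{Rate distortion dimension and the index of nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bounded solutions of a nonlinear elliptic equation on $\RR^d$ form a dynamical system,
often of infinite dimension.
We prove that the rate distortion dimension of every invariant measure on such a system is at most
the von Neumann dimension of the kernel of the linearized equation.
Our main theorem is an analogue of the Sard--Smale theorem:
for equations of Laplace or Dirac type, almost every periodic perturbation improves this bound to the $L^2$-index,
simultaneously for all ergodic measures of positive entropy.
In particular, after perturbation, the Ruelle inequality for Brody curves holds in every closed almost complex manifold,
and Lipschitz harmonic maps have zero mean dimension.
For a Dirac operator that is surjective on $L^2$, with a generic bounded nonlinearity,
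we show that the mean dimension equals the index.
\end{abstract}

\maketitle

\section{Main results} \label{section: main results}

We study the size of the space of bounded solutions of a nonlinear elliptic equation on $\RR^d$.
On a closed manifold the corresponding question has a classical answer in two parts.
The kernel of the linearized operator bounds the dimension of the moduli space, and,
by the Sard--Smale theorem \cite{Smale}, a generic perturbation brings this dimension down to the index.
Our aim is to prove both bounds on $\RR^d$, with all dimensions counted per unit volume.

Gromov \cite{Gromov} introduced \textit{mean dimension} in order to count parameters per unit volume.
One of his questions was whether a generic local equation has the expected mean dimension,
namely the number of unknowns minus the number of equations.
(The algebraic version of this question for subshifts has recently been answered in the negative \cite{CWZZ}.)
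For an elliptic equation the expected value is the index per unit volume.
Formulas of this kind are known for Brody curves (Lipschitz holomorphic maps from $\mathbb{C}$) in $\mathbb{C}P^N$
\cite{MT, T_Brody} and for instantons on $\RR\times S^3$ \cite{T_YM}.

The variational principle of Lindenstrauss and Tsukamoto \cite{LT, T_VP} turns this into a question about invariant measures
and their \textit{rate distortion dimension} \cite{KD}.
Tsukamoto \cite{T_random} proved a ``Ruelle inequality'' for invariant measures on the space of Brody curves in $\mathbb{C}P^N$:
the rate distortion dimension is at most $2(N+1)$ times the mean area.
Liu, Wang and Wu \cite{LWW} obtained bounds for arbitrary projective manifolds, and proved Gromov's conjecture that
the mean dimension is positive exactly when the manifold contains a rational curve.
These works use special features of the equation, such as positivity of curvature or complex algebraic geometry.
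We know of no earlier transversality theorem for this problem.
The usual argument does not apply, because the linearized operator need not be Fredholm, and a single perturbation
has to control infinitely many regions of $\RR^d$ and uncountably many invariant measures.

We now describe the equations.
Let $d\geq 2$ and $\TT^d=\RR^d/\ZZ^d$.
Let $Z\subset \TT^d\times\RR^m$ be a properly embedded submanifold whose projection to $\TT^d$ is a submersion.
The basic example is $Z=\TT^d\times N$ for a closed manifold $N\subset \RR^m$.
Let $E\subset Z\times \RR^m$ be the tangent bundle along the fibers, and let $F\subset Z\times\RR^{m'}$ be another vector subbundle.
We write $\Pi^E$ and $\Pi$ for the orthogonal projections onto $E$ and $F$.
A \textbf{section} is a smooth map $u\colon \RR^d\to\RR^m$ such that $\tilde u(x):=(x \bmod \ZZ^d,u(x))$ belongs to $Z$ for all $x$.
Sections are not assumed to be periodic.
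We consider a differential operator of order $k\geq 1$,
\[ P(u)(x)=P\left(x,u(x),\nabla u(x),\dots,\nabla^k u(x)\right)\in F_{\tilde u(x)}, \]
which is smooth in all its arguments and $\ZZ^d$-periodic in $x$.
We always assume that $P$ is \textbf{elliptic}: at every section, the principal symbol of its linearization is an isomorphism
from $E$ to $F$ for every nonzero covector.
A \textbf{perturbation} is a smooth map $g\colon \TT^d\times\RR^m\to\RR^{m'}$ that is bounded together with each of its derivatives.
Our equation is
\begin{equation} \label{eq: equation}
   P(u)=\Pi g(x,u).
\end{equation}

Let $\M$ be a nonempty set of solutions of (\ref{eq: equation}) that is invariant under translation by $\ZZ^d$,
closed under locally uniform convergence, and bounded in $C^j(\RR^d)$ for every $j$.
We call
\[ \X=\{\tilde u(\cdot+t)\mid u\in\M,\ t\in\RR^d\} \]
a \textbf{moduli space} of (\ref{eq: equation}).
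It is compact with respect to the metric
\[ \dd(U,U')=\sup_{x\in\RR^d}2^{-|x|_\infty}\operatorname{dist}\left(U(x),U'(x)\right), \]
where $\operatorname{dist}$ is the flat distance on $\TT^d\times\RR^m$.
The group $\RR^d$ acts on $\X$ by $T^tU=U(\cdot+t)$.
Let $\mathscr{M}^T(\X)$ be the set of invariant Borel probability measures.
Every $\mu\in\mathscr{M}^T(\X)$ has the form $\int_{[0,1)^d}T^t_*\mu_0\,dt$ for a unique $\ZZ^d$-invariant probability measure $\mu_0$ on $\M$.
The measure $\mu$ is ergodic if and only if $\mu_0$ is, and the two measures have the same entropy.
We write $\mdim(\X)$ for the mean dimension of $(\X,T)$, and $\urdim(\mu)$ and $\lrdim(\mu)$ for the upper and lower
rate distortion dimensions with respect to $\dd$. The definitions are recalled in \S \ref{subsection: rate distortion}.

For $u\in\M$ let $L_u$ be the linearization of (\ref{eq: equation}) at $u$, and let $L_u^*$ be its formal adjoint.
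Take orthonormal bases $\{v_i\}$ and $\{\psi_i\}$ of their kernels in $L^2(\RR^d)$, and set
\[ \kappa(u,x)=\sum_i|v_i(x)|^2,\qquad \kappa^*(u,x)=\sum_i|\psi_i(x)|^2. \]
These functions are bounded. The \textbf{von Neumann dimensions} of the two kernels are
\[ \dim_\mu\ker L=\int_\M\int_{[0,1]^d}\kappa\,dx\,d\mu_0,\qquad
   \dim_\mu\ker L^*=\int_\M\int_{[0,1]^d}\kappa^*\,dx\,d\mu_0, \]
and the \textbf{$L^2$-index} is
\[ \ind(\mu)=\dim_\mu\ker L-\dim_\mu\ker L^*. \]
All dimensions are real. The two terms on the right are usually hard to compute, but their difference is given by a
topological formula (\S \ref{subsection: index}).

Our first result is a Ruelle inequality for an arbitrary elliptic equation.

\begin{theorem} \label{theorem: kernel}
Let $\X$ be a moduli space of (\ref{eq: equation}) for any $g$. Then every $\mu\in\mathscr{M}^T(\X)$ satisfies
\[ \urdim(\mu)\leq \dim_\mu\ker L. \]
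\end{theorem}

We say that $P$ is of \textbf{Laplace--Dirac type} if for every $g$ there is a smooth map
$A\colon\TT^d\times\RR^m\times\RR^{md}\to\RR^m$ such that all solutions of (\ref{eq: equation}) satisfy
\begin{equation} \label{eq: Laplace}
   \Delta u=A(x,u,\nabla u).
\end{equation}
Semilinear systems $\Delta u=f(x,u,\nabla u)$ and the harmonic map equation are of this type.
So are the pseudoholomorphic curve equation and nonlinear Dirac equations, as one sees by differentiating them once.

In \S \ref{subsection: Gaussian} we define an explicit Gaussian probability measure on the space of perturbations.
The phrase ``almost every $g$'' refers to this measure.
It gives positive mass to every $C^\infty$-neighborhood of $0$.
Since any fixed perturbation can be absorbed into $P$, the following theorem holds in particular for a $C^\infty$-dense set of $g$.
It is the main result of the paper.

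\begin{theorem} \label{theorem: index}
Suppose that $P$ is of Laplace--Dirac type. Then almost every $g$ has the following property.
For every moduli space $\X$ of (\ref{eq: equation}) and every ergodic $\mu\in\mathscr{M}^T(\X)$ of positive entropy,
\[ 0\leq \urdim(\mu)\leq \ind(\mu). \]
\end{theorem}

The exceptional set of $g$ depends on neither $\X$ nor $\mu$.
There is no assumption on the spectrum of $L_u$, and none on $\mu$ beyond ergodicity and positive entropy.
Tsukamoto's theorem on ergodic decomposition \cite{T_ergodic} extends the bound to all invariant measures:

\begin{corollary} \label{corollary: mean dimension}
Suppose that $P$ is of Laplace--Dirac type. For almost every $g$, every moduli space $\X$ of (\ref{eq: equation}) satisfies the following.
\begin{enumerate}
  \item If $\mu=\int\nu\,d\lambda(\nu)$ is the ergodic decomposition of $\mu\in\mathscr{M}^T(\X)$, then
        $\urdim(\mu)\leq\int\max\left(0,\ind(\nu)\right)d\lambda(\nu)$.
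  \item $\mdim(\X)\leq\max\left(0,\sup_{\mu}\ind(\mu)\right)$.
  \item If $\ind(\mu)<0$ for every ergodic $\mu$, then $\X$ has zero topological entropy.
\end{enumerate}
\end{corollary}

Here are two geometric cases. In both, $N$ is a closed manifold, $Z=\TT^d\times N$ and $F=E=TN$.
By elliptic regularity the solutions with $|\nabla u|\leq K$, if there are any, form a moduli space.

\begin{corollary} \label{corollary: geometry}
\begin{enumerate}
  \item Let $J$ be an almost complex structure on $N$, and let $c_1$ be a closed $2$-form representing its first Chern class.
  Let $d=2$, and consider the inhomogeneous Cauchy--Riemann equation of Gromov \cite{Gromov85},
  \[ \partial_1u+J(u)\partial_2u=\Pi g(x,u). \]
  For almost every $g$, every ergodic measure $\mu$ of positive entropy on a moduli space satisfies
  \begin{equation} \label{eq: Chern}
     \urdim(\mu)\leq 2\int_\M\left(\int_{[0,1]^2}u^*c_1\right)d\mu_0(u).
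  \end{equation}
  \item Let $N\subset\RR^m$ be a Riemannian submanifold and let $\tau(u)$ denote the tension field.
  For almost every $g$, every moduli space of $\tau(u)=\Pi g(x,u)$ has zero mean dimension, and all its invariant measures have
  zero rate distortion dimension.
\end{enumerate}
\end{corollary}

For holomorphic maps to $\mathbb{C}P^N$, the right-hand side of (\ref{eq: Chern}) is exactly the bound of \cite{T_random}.
Thus that inequality is the generic behavior in every almost complex manifold.
The perturbation cannot be omitted in either part of the corollary.
Brody curves in $\mathbb{C}P^1$ have positive mean dimension \cite{Gromov, MT}.
They are harmonic maps, so (2) fails for $g=0$.
They are also Brody curves in any smooth quartic surface that contains a line. Such a surface has $c_1=0$, so (1) fails for $g=0$ as well.

The next theorem shows that the bound of Theorem \ref{theorem: index} is sharp.
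Let $E$ and $F$ be Euclidean vector bundles of the same rank over $\TT^d$.
Let $D$ be a \textbf{Dirac operator} from $E$ to $F$, that is, a linear first order operator whose principal symbol satisfies
$\sigma(\zeta)^*\sigma(\zeta)=|\zeta|^2$.
Let $\ind D$ be its Fredholm index on $\TT^d$.
We embed $E$ and $F$ in trivial bundles and take $Z$ to be the total space of $E$.

\begin{theorem} \label{theorem: formula}
Suppose that there is $c>0$ with $\norm{D^*\psi}_{L^2}\geq c\norm{\psi}_{L^2}$ for all compactly supported smooth $\psi$ on $\RR^d$.
Let $f\colon E\to F$ be any bounded smooth fiber-preserving map.
Let $\X_K$ be the moduli space formed by all solutions of
\[ Du=f(x,u)+\Pi g(x,u),\qquad \sup_{\RR^d}|u|\leq K. \]
Then for almost every $g$ and all sufficiently large $K$,
\[ \mdim(\X_K)=\sup_{\mu\in\mathscr{M}^T(\X_K)}\lrdim(\mu)=\sup_{\mu\in\mathscr{M}^T(\X_K)}\urdim(\mu)=\ind D. \]
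\end{theorem}

For example, $D$ may be the $\bar\partial$-operator of a line bundle of degree $e>0$ over $\TT^2$, and then the answer is $2e$.
The nonlinearity $f$ need not be small, so the operators $L_u$ need not be surjective.

The proof of Theorem \ref{theorem: index} has two ingredients.
First, positive entropy and unique continuation imply that the graph of a typical solution over a large cube,
when projected to $Z$, stays quantitatively away from itself at most points (Proposition \ref{proposition: separation}).
A periodic perturbation can then be varied independently at these points.
Second, we count pairs of a perturbation and a solution at precision $\varepsilon$.
Each dimension of the kernel multiplies the number of pairs by about $1/\varepsilon$,
and each dimension of the cokernel multiplies the probability that a given pair occurs by about $\varepsilon$.
The expected number of solutions is therefore governed by the index (Proposition \ref{proposition: counting}).
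This use of separated orbits to make a perturbation argument quantitative has precedents in the study of periodic points
\cite{Yomdin, KH}, and ``almost every'' is in the spirit of prevalence \cite{HSY}.

\begin{remark}
Our results have two limitations.
We prove a matching lower bound for positive index only in the setting of Theorem \ref{theorem: formula}.
Also, our perturbations depend periodically on $x$. We do not treat perturbations of the metric or of the almost complex structure
of the target alone.
\end{remark}

\section{Rate distortion function and elliptic estimates}

This section collects the tools for the proofs.
Logarithms have base two.
We write $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ for the $L^2$-norm and inner product,
$|\Omega|$ for Lebesgue measure, and $B(x,t)$ for the closed Euclidean ball.
The closed $j$-neighborhood of $\Omega\subset\RR^d$ in the max-norm is denoted by $\Omega^{+j}$.

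We fix an integer $p$ that is large compared with $d$ and $k$.
A section or a perturbation is \textbf{$K$-bounded} if its $C^p$-norm is at most $K$.
The letter $C$ denotes constants that may change from line to line.
Unless we say otherwise, they depend only on $Z$, $F$, $P$ and a number $K$ bounding the sections and perturbations under discussion.

\subsection{Rate distortion function} \label{subsection: rate distortion}

Let $T$ be a continuous action of $\RR^d$ on a compact metric space $(\X,\dd)$, and set
$\dd_\ell(U,U')=\sup_{t\in[0,\ell)^d}\dd(T^tU,T^tU')$.
Consider the finite open covers of $\X$ by sets of $\dd_\ell$-diameter less than $\varepsilon$.
Let $\#(\X,\dd_\ell,\varepsilon)$ be their least cardinality, and let $\widim_\varepsilon(\X,\dd_\ell)+1$ be their least multiplicity.
The \textbf{mean dimension} and the \textbf{upper metric mean dimension} \cite{Gromov, LW} are, respectively,
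\[ \lim_{\varepsilon\to0}\lim_{\ell\to\infty}\frac{\widim_\varepsilon(\X,\dd_\ell)}{\ell^d},\qquad
   \limsup_{\varepsilon\to0}\lim_{\ell\to\infty}\frac{\log\#(\X,\dd_\ell,\varepsilon)}{\ell^d\log(1/\varepsilon)}. \]
For $\mu\in\mathscr{M}^T(\X)$, the \textbf{rate distortion function} $R(\dd,\mu,\varepsilon)$ is the infimum of $I(U;Y)/\ell^d$.
Here $I$ is mutual information, $\ell>0$, the random variable $U$ has law $\mu$, and $Y=(Y_t)_{t\in[0,\ell)^d}$ is a random measurable map
from $[0,\ell)^d$ to $\X$ with
\[ \mathbb{E}\left(\ell^{-d}\int_{[0,\ell)^d}\dd(T^tU,Y_t)\,dt\right)<\varepsilon. \]
See \cite[\S 2.3]{T_ergodic}.
The numbers $\urdim(\mu)$ and $\lrdim(\mu)$ are the upper and lower limits of $R(\dd,\mu,\varepsilon)/\log(1/\varepsilon)$ as $\varepsilon\to0$.
We use two results of Tsukamoto.

\begin{theorem}[{\cite[Theorem 1.1]{T_ergodic}, \cite[Theorem 1.3]{T_VP}}] \label{theorem: Tsukamoto}
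\begin{enumerate}
  \item If the upper metric mean dimension is finite and $\mu=\int\nu\,d\lambda(\nu)$ for a probability measure $\lambda$ on
  $\mathscr{M}^T(\X)$, then $\urdim(\mu)\leq\int\urdim(\nu)\,d\lambda(\nu)$.
  \item $\mdim(\X)\leq\sup_{\mu\in\mathscr{M}^T(\X)}\lrdim(\mu)$.
\end{enumerate}
\end{theorem}

From now on $\X$ is a moduli space.

\begin{lemma} \label{lemma: coding}
Let $n\geq1$ and $\ell>2n+1$ be integers, and let $\varepsilon\geq2^{-n}$.
Let $\mathcal{P}$ be a finite Borel partition of $\M$ whose atoms have diameter at most $\varepsilon$ in $C^0([0,\ell]^d)$. Then
\[ \#(\X,\dd_{\ell-2n-1},C\varepsilon)\leq2^{dn}\,\#\mathcal{P},\qquad
   R(\dd,\mu,C\varepsilon)\leq\frac{H_{\mu_0}(\mathcal{P})+dn}{(\ell-2n-1)^d}. \]
\end{lemma}

\begin{proof}
Write $U\in\X$ uniquely as $T^t\tilde u$ with $t\in[0,1)^d$ and $u\in\M$.
Classify $U$ by the dyadic cube of side $2^{-n}$ containing $t$ and by the atom containing $u(\cdot-(n,\dots,n))$.
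Let $U$ and $U'$ lie in one class and let $s\in[0,\ell-2n-1)^d$.
Then $\operatorname{dist}(U(x+s),U'(x+s))$ is at most $\varepsilon+C2^{-n}$ for $|x|_\infty\leq n$, and at most $C$ for all $x$.
So each class has $\dd_{\ell-2n-1}$-diameter less than $C\varepsilon$, which gives the first inequality.
For the second, let $Y$ be the orbit of a fixed representative of the class of $U$.
Then $I(U;Y)\leq H(Y)\leq H_{\mu_0}(\mathcal{P})+dn$.
\end{proof}

\begin{lemma} \label{lemma: zero entropy}
If $\mu$ has zero entropy, then $\urdim(\mu)=0$.
\end{lemma}

\begin{proof}
Fix $n$ and a finite Borel partition of $\M$ into sets of diameter at most $2^{-n}$ in $C^0([0,1]^d)$.
The join of its translates over $\{0,\dots,\ell-1\}^d$ has entropy $o(\ell^d)$.
Lemma \ref{lemma: coding} with $\ell\to\infty$ gives $R(\dd,\mu,C2^{-n})=0$.
\end{proof}

\subsection{Nearby solutions} \label{subsection: nearby}

Let $u_0$ be a $K$-bounded section and $g$ a $K$-bounded perturbation.
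A section $u$ close to $u_0$ is described by its \textbf{coordinate}
\[ v=\Pi^E_{\tilde u_0}(u-u_0). \]
Indeed, the inverse function theorem gives $u=\Psi(x,u_0,v)$ for a smooth map $\Psi$. Set
\[ \Phi_g(v)=\Pi_{\tilde u_0}\left(P(u)-\Pi_{\tilde u}\,g(x,u)\right). \]
If $u_0$ solves (\ref{eq: equation}), then $D\Phi_g(0)=L_{u_0}$.
Replacing $g$ by $g'$ changes the coefficients of $D\Phi_g(0)$ by at most $C\norm{g-g'}_{C^1}$.

There is $\rho_0=\rho_0(K)>0$ for which the following holds.
Let $u$ and $u'$ be $K$-bounded sections within distance $\rho\leq\rho_0$ of $u_0$ in $C^k(\Omega)$, with coordinates $v$ and $v'$.
On $\Omega$, each of $u-u'$ and $v-v'$ is obtained from the other by multiplication with a matrix function of $C^{k+1}$-norm at most $C$.
Moreover
\begin{equation} \label{eq: difference}
   \Phi_g(v)-\Phi_g(v')=\tilde L(v-v'),\qquad \tilde L:=\int_0^1D\Phi_g\left(v'+t(v-v')\right)dt.
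\end{equation}
The coefficients of $\tilde L$ have $C^1$-norm at most $C$, and they differ from those of $D\Phi_g(0)$ by at most $C\rho$.
So $\tilde L$ is uniformly elliptic when $\rho_0$ is small.
The interior Schauder estimate \cite{DN} and interpolation give, for every unit cube $\square$ with $\square^{+1}\subset\Omega$,
\begin{equation} \label{eq: Schauder}
   \norm{w}_{C^{k,1/2}(\square)}\leq C\left(\lVert\tilde Lw\rVert_{C^1(\square^{+1})}+\norm{w}_{L^2(\square^{+1})}\right).
\end{equation}

The next lemma is a rough count of approximate solutions.
It uses the device of gaining one bit of precision while shrinking the domain, as in Collet--Eckmann \cite{CE}.

\begin{lemma} \label{lemma: rough count}
Let $\Omega$ be a finite union of unit lattice cubes, $j\geq1$ an integer, and $g$ a $K$-bounded perturbation.
The $K$-bounded sections $u$ with
\[ \norm{P(u)-\Pi g(x,u)}_{C^1(\Omega^{+j})}\leq2^{-j} \]
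can be partitioned into at most $2^{Cj|\Omega^{+j}|}$ Borel sets of diameter at most $2^{-j}$ in $C^k(\Omega)$.
\end{lemma}

\begin{proof}
For $i=0,\dots,j$ we construct a partition into sets of diameter at most $2^{-i}$ in $C^k(\Omega^{+(j-i)})$.
By the Arzel\`a--Ascoli theorem, a ball of fixed radius in $C^{k,1/2}([0,1]^d)$ splits into boundedly many Borel sets
of $C^k$-diameter at most $1/2$.
Applying this on each cube, we get a partition for $i=0$ with at most $2^{C|\Omega^{+j}|}$ atoms.

Now take an atom at stage $i<j$ and fix an element $u_0$ of it.
Every $u$ in the atom satisfies $\norm{u-u_0}_{C^{k,1/2}(\square)}\leq C2^{-i}$ on each lattice cube $\square\subset\Omega^{+(j-i-1)}$.
If $2^{-i}>\rho_0$, this follows from $K$-boundedness.
Otherwise it follows from (\ref{eq: difference}) with $v'=0$ and (\ref{eq: Schauder}), because $\tilde Lv$ has $C^1$-norm at most $C2^{-j}$.
Apply the Arzel\`a--Ascoli theorem to $2^i(u-u_0)$ on each cube.
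This splits the atom into at most $2^{C|\Omega^{+j}|}$ sets suitable for stage $i+1$.
\end{proof}

By Lemmas \ref{lemma: coding} and \ref{lemma: rough count}, every moduli space has finite upper metric mean dimension.
So Theorem \ref{theorem: Tsukamoto} (1) applies to it.

\subsection{Kernel and cokernel over a cube} \label{subsection: linear}

Let $u$ be a $K$-bounded solution of (\ref{eq: equation}) for a $K$-bounded $g$, and write $L=L_u$.
This operator is uniformly elliptic. It is closed on the Sobolev space $H^k$, and $\norm{w}_{H^k}\leq C(\norm{Lw}+\norm{w})$.
For $0\leq\sigma\leq1$ let $\Theta_\sigma$ be the spectral projection of $L^*L$ for the interval $[0,\sigma^2]$.
By elliptic regularity and the Sobolev embedding,
\begin{equation} \label{eq: smoothing}
   \norm{v}_{C^1}+\norm{v}_{H^{d+2}}\leq C\norm{v}\qquad(v\in\operatorname{Im}\Theta_1\text{ or }v\in\ker L^*).
\end{equation}
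Set $\kappa_\sigma(u,x)=\sum_i|v_i(x)|^2$, where $\{v_i\}$ is an orthonormal basis of $\operatorname{Im}\Theta_\sigma$.
By (\ref{eq: smoothing}), the components of evaluation at $x$ are represented on $\operatorname{Im}\Theta_1$ by vectors
$e_{x,1},\dots,e_{x,m}$ of norm at most $C$. We have $\kappa_\sigma(u,x)=\sum_i\norm{\Theta_\sigma e_{x,i}}^2$.
The same reasoning applies to $\ker L^*$. Hence
\begin{equation} \label{eq: densities}
   \kappa_\sigma\leq C,\qquad\kappa^*\leq C,\qquad\kappa_\sigma\downarrow\kappa\quad(\sigma\downarrow0).
\end{equation}
These densities are Borel functions of $(g,u,x)$, because the resolvents of $L^*L$ and $LL^*$ depend
strongly continuously on the $K$-bounded pair $(g,u)$.

\begin{lemma} \label{lemma: linear}
Let $\ell\geq2$ be an integer, $Q=[0,\ell]^d$, and $S\subset Q$ a Borel set.
\begin{enumerate}
  \item There is a subspace $V$ of $L^2(Q^{+1})$ with $\dim V\leq\int_{Q^{+1}}\kappa_{1/\ell}(u,x)\,dx+C\ell^{d-1}$ such that
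  \[ \norm{w}_{H^k}\leq C\ell^2\left(\norm{\pi_Vw}+\norm{Lw}\right) \]
  for all smooth $w$ supported in $Q^{+1}$. Here $\pi_V$ is the orthogonal projection onto $V$.
  \item There is a finite dimensional subspace $W\subset\ker L^*$ with $\dim W\geq\int_S\kappa^*(u,x)\,dx-C\ell^{d-1}$ such that
  \[ \int_S|\psi|^2dx\geq\ell^{-2}\norm{\psi}^2\qquad(\psi\in W). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\Theta=\Theta_{1/\ell}$.
Its compression to $L^2(Q^{+1})$ is a positive contraction with trace $\int_{Q^{+1}}\kappa_{1/\ell}\,dx\leq C\ell^d$.
Let $V$ be the span of the eigenvectors with eigenvalue greater than $1-1/\ell$. The bound on $\dim V$ follows.
For $w$ supported in $Q^{+1}$,
\[ \norm{w}^2=\norm{\Theta w}^2+\norm{(1-\Theta)w}^2\leq\norm{\pi_Vw}^2+\left(1-\frac1\ell\right)\norm{w}^2+\ell^2\norm{Lw}^2. \]
Thus $\norm{w}^2\leq\ell\norm{\pi_Vw}^2+\ell^3\norm{Lw}^2$, and the elliptic estimate gives the claim.

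(2) Let $s_i\leq1$ be the singular values of the restriction map $\ker L^*\to L^2(S)$.
We have $\sum s_i^2=\int_S\kappa^*dx$.
The restriction map from $H^{d+2}(\RR^d)$ to $L^2$ of a unit cube is of trace class.
Summing over the unit cubes of $Q$ and using (\ref{eq: smoothing}), we get $\sum s_i\leq C\ell^d$.
So the singular values below $1/\ell$ contribute at most $C\ell^{d-1}$ to $\sum s_i^2$.
Let $W$ be the span of the singular vectors with $s_i\geq1/\ell$.
\end{proof}

\subsection{The index theorem} \label{subsection: index}

This subsection is needed only for Corollary \ref{corollary: geometry} and Theorem \ref{theorem: formula}.
The space $\X$ is a compact foliated space whose leaves are the orbits.
The measure $\mu_0$ is an invariant transverse measure, and the operators $L_u$ form a leafwise elliptic operator.
We may assume that all leaves are copies of $\RR^d$, by taking the product of $\M$ with a free $\ZZ^d$-odometer.
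This does not change $\ind(\mu)$.
The index theorem of Connes (\cite{Connes}; see \cite[Chapter VIII]{MS} for foliated spaces) says that $\ind(\mu)$ is the
$\mu$-average of the Atiyah--Singer integrand of the principal symbol. We use the following cases.
\begin{enumerate}
  \item[(I1)] If $L_u$ is formally self-adjoint up to terms of order zero, then $\ind(\mu)=0$.
  \item[(I2)] If $d=2$ and $L_u$ is a Cauchy--Riemann operator on $u^*TN$ up to terms of order zero, then
  $\ind(\mu)=2\int_\M\int_{[0,1]^2}u^*c_1\,d\mu_0(u)$.
  \item[(I3)] If $L_u$ is the lift of a fixed elliptic operator $D$ on $\TT^d$ up to terms of order zero, then $\ind(\mu)=\ind D$.
  For $L_u=D$ this is Atiyah's theorem \cite{Atiyah}.
\end{enumerate}

\section{Proofs of the main theorems}

In this section we prove Theorems \ref{theorem: kernel} and \ref{theorem: index} and the two corollaries.
To each natural number $n$ we attach the parameters
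\begin{equation} \label{eq: scales}
  \begin{gathered}
   \ell=n^2,\qquad Q=[0,\ell]^d,\qquad q=2^{\lceil n^{1/3}\rceil},\qquad r=q^{-1/2},\\
   \rho=2^{-\lceil\sqrt n\rceil},\qquad a_n=2^{-n^{2/3}},\qquad\varepsilon_n=2^{-n+\sqrt n}.
  \end{gathered}
\end{equation}
Only their relative sizes matter.
In the list $\ell,\,q,\,1/\rho,\,1/a_n,\,2^n$, each term eventually exceeds every fixed power of the preceding one.
For a section $u$ we define its \textbf{separated set} by
\[ S_n(u)=\left\{x\in[2n,\ell-2n]^d\;\middle|\;
   \begin{array}{l}|u(x)-u(x+z)|>r\text{ for all }z\in\ZZ^d\\ \text{with }0<|z|_\infty\leq2\ell\end{array}\right\}. \]

\subsection{Positive entropy and separation} \label{subsection: separation}

Here we prove the following proposition. It is the only place where the Laplace--Dirac condition is used.

\begin{proposition} \label{proposition: separation}
Suppose that $P$ is of Laplace--Dirac type. Let $\X$ be a moduli space of (\ref{eq: equation}) for any $g$, and let
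$\mu\in\mathscr{M}^T(\X)$ be ergodic and of positive entropy. Then
\[ \lim_{n\to\infty}\frac{1}{\ell^d}\int_\M|Q\setminus S_n(u)|\,d\mu_0(u)=0. \]
\end{proposition}

In this subsection the constants may also depend on $g$, $\M$ and $\mu$.
The first lemma is an approximate form of the relation between entropy and recurrence times \cite{OW}.
Set $s=\lceil(\log\ell)^{2/3}\rceil$.

\begin{lemma} \label{lemma: no repetition}
There is $\gamma>0$ such that, with $\mu_0$-probability tending to one as $n\to\infty$,
\begin{equation} \label{eq: no repetition}
   \max_{x\in[0,s]^d}|u(x)-u(x+z)|>\gamma\quad\text{for all $z\in\ZZ^d$ with $0<|z|_\infty\leq2\ell$}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the binary processes $b_y=1_{\{u_i(x_0+y)>t\}}$ $(y\in\ZZ^d)$, where $x_0\in[0,1)^d$, $1\leq i\leq m$ and
$\mu_0\left(u_i(x_0)=t\right)=0$.
Countably many of them generate the Borel $\sigma$-algebra of $\M$.
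So one of them has entropy $h>0$, and we fix it.
Let $\prec$ be the lexicographic order on $\ZZ^d$ or its reverse. The information functions
\[ \iota_y=-\log\mu_0\left(b_y\mid b_{y'},\,y'\prec y\right) \]
have mean $h$ for either order.
Choose $0<\eta<1/2$ whose binary entropy is less than $h/4$.
Then choose $\gamma>0$ with $\mu_0\left(|u_i(x_0)-t|\leq\gamma\right)<\eta/2$.

Let $\Lambda=\{0,\dots,s-1\}^d$. Call $u$ \textit{typical} if $\sum_{y\in\Lambda}\iota_y\geq hs^d/2$ for both orders, and
at most $\eta s^d$ points $y\in\Lambda$ satisfy $|u_i(x_0+y)-t|\leq\gamma$.
By the ergodic theorem, $u$ is typical with probability tending to one.
If a typical $u$ violates (\ref{eq: no repetition}) for some $z$, then the set
$\Lambda'=\{y\in\Lambda\mid b_y\neq b_{y+z}\}$ has at most $\eta s^d$ elements.
There are at most $2^{hs^d/4}$ such subsets of $\Lambda$.

Fix $z$ and $\Lambda'$, and use the order in which $z\prec0$.
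Let $\mathcal{E}_y$ be the event that $b_y\equiv b_{y+z}+1_{\Lambda'}(y)\pmod2$.
It prescribes $b_y$ as a function of the past of $y$.
So the conditional expectation of $2^{\iota_y}1_{\mathcal{E}_y}$ given that past is at most one.
Conditioning successively, starting from the last element of $\Lambda$, we obtain
\[ \int\prod_{y\in\Lambda}2^{\iota_y}1_{\mathcal{E}_y}\,d\mu_0\leq1. \]
Hence the typical points of $\bigcap_{y\in\Lambda}\mathcal{E}_y$ have measure at most $2^{-hs^d/2}$.
The sum over $z$ and $\Lambda'$ is at most $(4\ell+1)^d2^{-hs^d/4}$.
This tends to zero because $s^d\geq(\log\ell)^{4/3}$.
\end{proof}

Next we pass from a difference at one point to a difference at most points.
Let $u\in\M$, $z\in\ZZ^d$ and $w=u-u(\cdot+z)$. Both terms solve (\ref{eq: Laplace}), so
\begin{equation} \label{eq: inequality}
   |w|+|\nabla w|\leq C,\qquad|\Delta w|\leq C\left(|w|+|\nabla w|\right).
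\end{equation}
The interior $L^p$-estimates for the Laplacian then give, for $0<t\leq1$,
\begin{equation} \label{eq: local estimate}
   \max_{B(x,t)}\left(|w|+t|\nabla w|\right)^2\leq Ct^{-d}\int_{B(x,2t)}|w|^2.
\end{equation}
The following doubling inequality is standard \cite{GL}.
Since we need it for systems and with explicit dependence on $N$, we include the proof,
using the weighted frequency function of Kukavica \cite{Kukavica}.

\begin{lemma} \label{lemma: doubling}
Suppose that $w$ satisfies (\ref{eq: inequality}) and $\max_{B(x,1)}|w|\geq2^{-N}$ with $N\geq1$. Then
\[ \max_{B(x,2t)}|w|\leq2^{CN}\max_{B(x,t)}|w|\quad\text{for all }t>0. \]
\end{lemma}

\begin{proof}
Take the center to be $0$. For $0<t\leq4$ put $\phi=t^2-|x|^2$ and $\dot w=x\cdot\nabla w$.
With all integrals taken over $B(0,t)$, define
\[ H=\int|w|^2\phi,\qquad\mathcal{D}=\int|\nabla w|^2\phi^2,\qquad\mathcal{I}=4\int(w\cdot\dot w)\,\phi. \]
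Integration by parts gives
\begin{gather*}
   \mathcal{I}=\mathcal{D}+\int(w\cdot\Delta w)\,\phi^2,\qquad tH'=(d+2)H+\frac{\mathcal{I}}{2},\\
   t\mathcal{D}'=(d+2)\mathcal{D}+8\int|\dot w|^2\phi-2\int(\dot w\cdot\Delta w)\,\phi^2.
\end{gather*}
Let $Y=\dot w-\phi\Delta w/8$. Then $\mathcal{I}+\mathcal{D}=8\int(w\cdot Y)\phi$, and therefore
\[ \mathcal{I}\mathcal{D}\leq\frac{(\mathcal{I}+\mathcal{D})^2}{4}\leq16H\int|Y|^2\phi. \]
On the interval where $H>0$, the frequency $\nu=\mathcal{D}/H$ satisfies
\[ tH^2\nu'=H\left(8\int|Y|^2\phi-\frac18\int|\Delta w|^2\phi^3\right)-\frac{\mathcal{I}\mathcal{D}}{2}
   \geq-\frac H8\int|\Delta w|^2\phi^3. \]
By (\ref{eq: inequality}) we have $\int|\Delta w|^2\phi^3\leq C(t^4H+t^2\mathcal{D})$ and
$|\mathcal{I}-\mathcal{D}|\leq\mathcal{D}/2+CH$. Hence
\[ \nu'\geq-C(1+\nu),\qquad\frac\nu4-C\leq t(\log H)'\leq\nu+C. \]
The hypotheses give $H(2)\geq2^{-CN}$ and $H(4)\leq C$. So $\nu\leq CN$ at some point of $[2,4]$.
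It follows that $\nu\leq CN$ and $t(\log H)'\leq CN$ at all $t\leq2$ with $H(t)>0$.
In particular $H$ does not vanish on $(0,2]$, and $H(2t)\leq2^{CN}H(t)$ for $t\leq1$.

For $t\leq1/4$, the estimate (\ref{eq: local estimate}) now gives
\[ \max_{B(0,2t)}|w|^2\leq Ct^{-d-2}H(8t)\leq2^{CN}t^{-d-2}H(t)\leq2^{CN}\max_{B(0,t)}|w|^2. \]
For $t>1/4$ the claim follows from $|w|\leq C$ and $H(1/4)\geq2^{-CN}$.
\end{proof}

\begin{lemma} \label{lemma: sublevel}
For all large $n$, if $w$ satisfies (\ref{eq: inequality}) and $\max_{[0,s]^d}|w|>\gamma$, then
\[ \left|\{x\in[0,1]^d\mid|w(x)|\leq r\}\right|\leq\ell^{-d-1}. \]
\end{lemma}

\begin{proof}
If $\max_{B(x,1)}|w|\geq2^{-N}$, then Lemma \ref{lemma: doubling} gives $\max_{B(x,1/2)}|w|\geq2^{-CN}$.
Hence $\max_{B(x',1)}|w|\geq2^{-CN}$ whenever $|x'-x|\leq1/2$.
We repeat this at most $Cs$ times and then use Lemma \ref{lemma: doubling} again.
We obtain an integer $N\leq C^s=\ell^{o(1)}$ such that, for all $x\in[0,1]^d$ and $0<t\leq1$,
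\begin{equation} \label{eq: doubling}
   \max_{B(x,2t)}|w|\leq2^N\max_{B(x,t)}|w|,\qquad\max_{B(x,t)}|w|\geq(t/4)^N.
\end{equation}

Let $\square\subset[0,1]^d$ be a cube with side $t$ and center $x_0$, and put $t'=t/(4N)$.
Let $x_1$ be a maximum point of $|w|$ in $B(x_0,t/4)$.
As long as it is possible, choose $x_{i+1}\in B(x_i,t')$ with $|w(x_{i+1})|>2|w(x_i)|$.
A point $x_{N+1}$ would lie in $B(x_0,t/2)$ and contradict (\ref{eq: doubling}).
So the process stops at some $x_i$ with $i\leq N$.
Then $B(x_i,t')\subset\square$, and $|w|\leq2|w(x_i)|$ on this ball.
By the gradient estimate in (\ref{eq: local estimate}),
\[ |w|\geq\frac{|w(x_i)|}{2}\geq(t/32)^N\quad\text{on }B(x_i,t'/C). \]
Thus there is an integer $N'\leq CN$ with the following property.
If $\square$ is divided into $(N')^d$ equal subcubes, then $|w|\geq(t/32)^N$ on at least one of them.

Apply this to $[0,1]^d$, then to each of the remaining subcubes, and so on for $j$ generations.
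Outside a set of measure $(1-(N')^{-d})^j$ we get $|w|\geq\left(32(N')^j\right)^{-N}$.
Take $j=\lceil(d+1)(N')^d\log\ell\rceil$.
The exceptional set then has measure at most $\ell^{-d-1}$, and the lower bound is $2^{-\ell^{o(1)}}$.
For large $n$ this exceeds $r$, because $r\leq2^{-\ell^{1/6}/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition: separation}]
Let $\mathcal{B}(u)$ be the set of $x\in\RR^d$ such that $|u(x)-u(x+z)|\leq r$ for some $z\in\ZZ^d$ with $0<|z|_\infty\leq2\ell$.
If $u$ satisfies (\ref{eq: no repetition}), then Lemma \ref{lemma: sublevel} gives
$|\mathcal{B}(u)\cap[0,1]^d|\leq(4\ell+1)^d\ell^{-d-1}$.
By Lemma \ref{lemma: no repetition}, the mean of $|\mathcal{B}(u)\cap[0,1]^d|$ tends to zero.
By invariance, the mean of $|\mathcal{B}(u)\cap Q|$ is $o(\ell^d)$.
Finally, $Q\setminus[2n,\ell-2n]^d$ has measure $o(\ell^d)$.
\end{proof}

\subsection{The random perturbation} \label{subsection: Gaussian}

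Fix a smooth function $\theta\colon\RR\to[0,1]$ supported in $(-1,1)$ with $\sum_{i\in\ZZ}\theta(t-i)=1$.
For $x'\in q^{-1}\ZZ^d$ and $y'\in q^{-1}\ZZ^m$ set
\[ \theta_{x'}(x)=\prod_{i=1}^d\theta\left(q(x_i-x'_i)\right),\qquad\theta_{y'}(y)=\prod_{i=1}^m\theta\left(q(y_i-y'_i)\right). \]
Let $\Xi_n$ be the finite dimensional Euclidean space of families $\xi=(\xi_{[x'],y'})$ of vectors in $\RR^{m'}$,
indexed by $[x']\in q^{-1}\ZZ^d/\ZZ^d$ and $y'\in q^{-1}\ZZ^m\cap[-n,n]^m$. For $\xi\in\Xi_n$ define
\[ G_\xi(x,y)=\sum_{x',y'}\theta_{x'}(x)\,\theta_{y'}(y)\,\xi_{[x'],y'}. \]
This is $\ZZ^d$-periodic in $x$, and $\norm{G_\xi}_{C^j}\leq C_jq^j|\xi|_\infty$ for every $j$.
Let $\xi_n\in\Xi_n$ $(n\geq1)$ be independent standard Gaussian vectors. Our random perturbation is
\begin{equation} \label{eq: random perturbation}
   g=\sum_{n=1}^\infty a_nG_{\xi_n}.
\end{equation}
Since $\dim\Xi_n\leq q^C$, the probabilities of the events $|\xi_n|_\infty>q$ are summable.
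Hence almost surely $|\xi_n|_\infty\leq q$ for all large $n$, and the series converges in every $C^j$.
Given a $C^\infty$-neighborhood of $0$, a sufficiently late tail of the series and the complementary finite sum are independent,
and each is small with positive probability. So the neighborhood has positive measure.

The next lemma shows that periodic perturbations can imitate elements of the cokernel over the separated set.

\begin{lemma} \label{lemma: probe}
The following holds for all $n$ that are large in terms of $K$.
Let $u_0$ be a $K$-bounded solution for a $K$-bounded perturbation.
Let $W$ be the space of Lemma \ref{lemma: linear} (2) for $S=S_n(u_0)$.
Then there are linear maps $W\ni\psi\mapsto\xi(\psi)\in\Xi_n$ and $W\ni\psi\mapsto\hat\psi\in C^\infty(\RR^d,\RR^{m'})$ such that:
\begin{enumerate}
  \item $G_{\xi(\psi)}(x,y)=\hat\psi(x)$ whenever $x\in Q^{+2n}$ and $|y-u_0(x)|\leq1/q$.
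  \item $\hat\psi$ is supported in $[2n-1,\ell-2n+1]^d$.
  \item $\lVert\hat\psi\rVert_{C^0}\leq C\norm{\psi}$, $\lVert\hat\psi\rVert_{C^1}\leq Cq\norm{\psi}$ and $|\xi(\psi)|\leq q^C\norm{\psi}$.
  \item $\langle\hat\psi,\psi\rangle\geq\frac12\ell^{-2}\norm{\psi}^2$.
\end{enumerate}
In particular $\psi\mapsto\xi(\psi)$ is injective.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of points of $q^{-1}\ZZ^d$ at max-distance less than $1/q$ from $S_n(u_0)$.
Since $u_0$ is Lipschitz and $1/q=r^2$,
\begin{equation} \label{eq: grid separation}
   |u_0(x')-u_0(x'+z)|>r/2\qquad(x'\in\Gamma,\ z\in\ZZ^d,\ 0<|z|_\infty\leq2\ell).
\end{equation}
Set $\xi(\psi)_{[x'],y'}=\psi(x')$ if $x'\in\Gamma$ and $|y'-u_0(x')|\leq r/4$, and set all other entries equal to zero.
By (\ref{eq: grid separation}) no entry is assigned twice.
All these $y'$ lie in $[-n,n]^m$ for large $n$. Define
\[ \hat\psi=\sum_{x'\in\Gamma}\psi(x')\,\theta_{x'}. \]

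Let $(x,y)$ be as in (1), and consider a term of $G_{\xi(\psi)}(x,y)$ with $\theta_{x'}(x)\theta_{y'}(y)\neq0$.
Then $|y'-u_0(x')|\leq C/q<r/4$.
If $x'\in\Gamma$, the coefficient of this term is $\psi(x')$.
If $x'\notin\Gamma$, the coefficient is zero.
Otherwise there would be $x''\in\Gamma$ with $x'-x''\in\ZZ^d$, $0<|x'-x''|_\infty\leq2\ell$ and $|u_0(x')-u_0(x'')|<r/2$,
contrary to (\ref{eq: grid separation}).
Summing over $y'$ proves (1).

Property (2) is clear, and (3) follows from (\ref{eq: smoothing}).
The function $\omega=\sum_{x'\in\Gamma}\theta_{x'}$ is nonnegative and equals one on $S_n(u_0)$.
By (\ref{eq: smoothing}) we have $|\hat\psi-\omega\psi|\leq Cq^{-1}\norm{\psi}$ everywhere. Therefore
\[ \langle\hat\psi,\psi\rangle\geq\int_{S_n(u_0)}|\psi|^2dx-C\ell^dq^{-1}\norm{\psi}^2\geq\frac{1}{2\ell^2}\norm{\psi}^2. \qedhere \]
\end{proof}

\subsection{Counting solutions} \label{subsection: counting}

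For a $K$-bounded solution $u$ of (\ref{eq: equation}) set
\[ \alpha_n(u)=\int_{Q^{+1}}\kappa_{1/\ell}(u,x)\,dx,\qquad\beta_n(u)=\int_{S_n(u)}\kappa^*(u,x)\,dx. \]
Both lie between $0$ and $C\ell^d$. Fix $K$ and a real number $b$.
Let $N_n(g)$ be the largest number of $K$-bounded solutions of (\ref{eq: equation}) that satisfy
\begin{equation} \label{eq: small index}
   \alpha_n(u)-\beta_n(u)\leq b\ell^d
\end{equation}
and have mutual distances greater than $\varepsilon_n$ in $C^0(Q)$.
Define $N_n'(g)$ in the same way, with the condition $\alpha_n(u)\leq b\ell^d$ in place of (\ref{eq: small index}).

\begin{proposition} \label{proposition: counting}
Let $\delta>0$.
\begin{enumerate}
  \item If $g$ is $K$-bounded, then $N_n'(g)\leq2^{(b+\delta)n\ell^d}$ for all large $n$.
  \item Almost surely, if $g$ is $K$-bounded, then $N_n(g)\leq2^{(b+\delta)n\ell^d}$ for all large $n$.
\end{enumerate}
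\end{proposition}

\begin{proof}
We prove (2) first.
The sets $\{N_n\geq j\}$ are projections of Borel sets, so $N_n$ is universally measurable.
The same applies to the similar counting functions below.

Fix a large $n$. We condition on $g'=\sum_{j\neq n}a_jG_{\xi_j}$ and assume $\norm{g'}_{C^p}\leq K+1$.
Put $\mathcal{K}=\{\xi\in\Xi_n\mid|\xi|_\infty\leq q\}$ and $g_\xi=g'+a_nG_\xi$. For $\xi\in\mathcal{K}$ we have
\begin{equation} \label{eq: small perturbation}
   \norm{g_\xi-g'}_{C^p}\leq Ca_nq^{p+1}\leq\rho^2.
\end{equation}
Let $\mathbb{P}_n$ be the standard Gaussian measure on $\Xi_n$. We will show that
\begin{equation} \label{eq: expectation}
   \int_{\mathcal{K}}N_n(g_\xi)\,d\mathbb{P}_n(\xi)\leq2^{(b+o(1))n\ell^d},
\end{equation}
where the term $o(1)$ is uniform in $g'$.

\textbf{Step 1: A coarse partition.}
Let $\Sigma$ be the set of pairs $(\xi,u)$ such that $\xi\in\mathcal{K}$ and $u$ is a $K$-bounded solution for $g_\xi$
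satisfying (\ref{eq: small index}).
By (\ref{eq: small perturbation}), every such $u$ solves the equation for $g'$ up to an error of $C^1$-norm at most $\rho$.
Apply Lemma \ref{lemma: rough count} with $\Omega=Q^{+2n}$ and $j=\lceil\sqrt n\rceil$.
It divides $\Sigma$ into at most $2^{C\sqrt n\ell^d}$ Borel parts, in each of which the sections are within distance $\rho$ of one another
in $C^k(Q^{+2n})$.
This number of parts is negligible in (\ref{eq: expectation}), so it is enough to count the solutions in one part $\Sigma'$.

Choose $(\xi_0,u_0)\in\Sigma'$, and let $L$ be the linearization at $u_0$ of the equation for $g_{\xi_0}$.
Take $V$ and $W$ from Lemma \ref{lemma: linear} with $S=S_n(u_0)$.
We describe sections by their coordinates $v$ with respect to $u_0$.
Let $\Lambda\subset\Xi_n$ be a coset of the subspace $\xi(W)$ of Lemma \ref{lemma: probe}.
In Steps 2 and 3 we consider only pairs $(\xi,u)\in\Sigma'$ with $\xi\in\Lambda$.

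\textbf{Step 2: A fine partition.}
Let $\Omega$ be the closure of $Q^{+1}\setminus Q$.
By Lemma \ref{lemma: probe} (1) and (2), all the sections under consideration solve one and the same equation on $\Omega^{+n}$.
We have $n|\Omega^{+n}|\leq Cn^2\ell^{d-1}=C\ell^d$.
So Lemma \ref{lemma: rough count} divides the pairs into at most $2^{C\ell^d}$ sets, in each of which the sections are
within distance $2^{-n}$ of one another in $C^k(\Omega)$.

Take a cutoff function $\chi$ with $\chi=1$ on $Q$, $\operatorname{supp}\chi\subset Q^{+1}$ and $\norm{\chi}_{C^k}\leq C$.
We have $\norm{\chi v}\leq C\rho\ell^{d/2}\leq1$.
The unit ball of $V$ splits into at most $(5\cdot2^n)^{\dim V}$ sets of diameter at most $2^{-n}$.
We subdivide according to the set that contains $\pi_V(\chi v)$. This gives at most
\begin{equation} \label{eq: number of classes}
   2^{C\ell^d}(5\cdot2^n)^{\dim V}\leq2^{n\alpha_n(u_0)+C\ell^d}
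\end{equation}
classes.

\textbf{Step 3: Each class is small in both variables.}
Let $(\xi,u)$ and $(\xi',u')$ belong to the same class, and put $w=v-v'$.
There is a unique $\psi\in W$ with $a_n(\xi-\xi')=\xi(\psi)$.
By Lemma \ref{lemma: probe} (1), on $Q^{+2n}$ we have
\[ P(u)-\Pi_{\tilde u}\,g_{\xi'}(x,u)=\Pi_{\tilde u}\hat\psi,\qquad P(u')-\Pi_{\tilde u'}\,g_{\xi'}(x,u')=0. \]
So (\ref{eq: difference}), applied with the perturbation $g_{\xi'}$, gives
\begin{equation} \label{eq: equation for w}
   \tilde Lw=\Pi_{\tilde u_0}\Pi_{\tilde u}\hat\psi.
\end{equation}
By \S \ref{subsection: nearby} and (\ref{eq: small perturbation}), the coefficients of $\tilde L-L$ are bounded by $C\rho$.
So is $\Pi_{\tilde u}-\Pi_{\tilde u_0}$.
The commutator term $[\tilde L,\chi]w$ is supported in $\Omega$, where it is bounded by $C2^{-n}$.
Since $\chi\hat\psi=\hat\psi$, we obtain
\begin{equation} \label{eq: error}
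   L(\chi w)=\Pi_{\tilde u_0}\hat\psi+e,\qquad
   \norm{e}\leq C\ell^{d/2}\left(\rho\norm{\chi w}_{H^k}+\rho\norm{\psi}+2^{-n}\right).
\end{equation}

Take the inner product of this equation with $\psi$. The left-hand side vanishes because $L^*\psi=0$.
By Lemma \ref{lemma: probe} (4),
\[ \norm{\psi}\leq2\ell^2\norm{e}. \]
Then (\ref{eq: error}) and Lemma \ref{lemma: probe} (3) give $\norm{L(\chi w)}\leq\ell^C\norm{e}$.
We also have $\norm{\pi_V(\chi w)}\leq2^{-n}$. Hence Lemma \ref{lemma: linear} (1) yields
\[ \norm{\chi w}_{H^k}+\norm{\psi}\leq\ell^C\left(2^{-n}+\norm{e}\right). \]
Insert the bound on $e$ from (\ref{eq: error}). Since $\rho\ell^C\to0$, the terms containing $\rho$ can be absorbed into the left-hand side:
\[ \norm{\chi w}_{H^k}+\norm{\psi}\leq\ell^C2^{-n}. \]

This has two consequences.
First, $\norm{w}_{L^2(Q^{+1})}\leq\ell^C2^{-n}$, and the right-hand side of (\ref{eq: equation for w}) has $C^1$-norm at most $q\ell^C2^{-n}$.
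So (\ref{eq: Schauder}) gives
\begin{equation} \label{eq: close solutions}
   \norm{u-u'}_{C^0(Q)}\leq q\ell^C2^{-n}\leq\varepsilon_n.
\end{equation}
Second, by Lemma \ref{lemma: probe} (3),
\begin{equation} \label{eq: close parameters}
   |\xi-\xi'|\leq a_n^{-1}q^C\ell^C2^{-n}\leq\eta_n:=2^{-n+2n^{2/3}}.
\end{equation}

\textbf{Step 4: Integration.}
The conditional measure of $\mathbb{P}_n$ on $\Lambda$ is a standard Gaussian measure in dimension $\dim W$.
Its density is at most one.
By (\ref{eq: close parameters}), the parameters $\xi$ occurring in a given class lie in a cube of side $\eta_n$ in $\Lambda$.
The conditional measure of this cube is at most
\[ \eta_n^{\dim W}\leq\eta_n^{\beta_n(u_0)-C\ell^{d-1}}\leq2^{-n\beta_n(u_0)+Cn^{2/3}\ell^d}. \]
By (\ref{eq: close solutions}), a family of solutions with mutual distances greater than $\varepsilon_n$ has at most one member in each class.
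For a given $\xi\in\Lambda$, the size of such a family in $\Sigma'$ is therefore at most the number of classes whose cube contains $\xi$.
By (\ref{eq: number of classes}) and (\ref{eq: small index}), the conditional expectation of this number is at most
\[ 2^{n\left(\alpha_n(u_0)-\beta_n(u_0)\right)+Cn^{2/3}\ell^d}\leq2^{\left(b+Cn^{-1/3}\right)n\ell^d}. \]
Integrating over the cosets $\Lambda$ and summing over the parts $\Sigma'$, we get (\ref{eq: expectation}).

If the random perturbation $g$ is $K$-bounded and $\xi_n\in\mathcal{K}$, then $\norm{g'}_{C^p}\leq K+1$.
By (\ref{eq: expectation}) and Markov's inequality, for large $n$ the event
\[ \left\{g\text{ is $K$-bounded},\quad|\xi_n|_\infty\leq q,\quad N_n(g)>2^{(b+\delta)n\ell^d}\right\} \]
has probability at most $2^{-\delta n\ell^d/2}$. The Borel--Cantelli lemma proves (2).

For (1), carry out Steps 1--3 with $g'=g$, $\mathcal{K}=\Lambda=\{0\}$ and $W=0$, for the solutions with $\alpha_n(u)\leq b\ell^d$.
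By (\ref{eq: number of classes}) and (\ref{eq: close solutions}), they are covered by $2^{(b+o(1))n\ell^d}$ sets of diameter at most $\varepsilon_n$.
\end{proof}

\subsection{Proofs of Theorems \ref{theorem: kernel} and \ref{theorem: index}}

It remains to convert these counts into bounds on the rate distortion function.

\begin{lemma} \label{lemma: conclusion}
Let $\mu\in\mathscr{M}^T(\X)$ and $b'\in\RR$.
Let $\M_n\subset\M$ be Borel sets with $\mu_0(\M_n)\to1$.
Suppose that, for large $n$, every subset of $\M_n$ with mutual distances greater than $\varepsilon_n$ in $C^0(Q)$ has at most
$2^{b'n\ell^d}$ elements. Then $0\leq\urdim(\mu)\leq b'$.
\end{lemma}

\begin{proof}
The set $\M_n$ is nonempty for large $n$, so $b'\geq0$.
Using a maximal separated subset, divide $\M_n$ into at most $2^{b'n\ell^d}$ Borel sets of diameter at most $2\varepsilon_n$ in $C^0(Q)$.
By Lemma \ref{lemma: rough count}, divide $\M\setminus\M_n$ into at most $2^{Cn\ell^d}$ such sets.
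The resulting partition has entropy at most
\[ 1+b'n\ell^d+Cn\ell^d\mu_0(\M\setminus\M_n). \]
Lemma \ref{lemma: coding} gives $R(\dd,\mu,C\varepsilon_n)\leq(b'+o(1))n$.
The claim follows because $R$ is monotone in $\varepsilon$ and $\log(1/\varepsilon_n)=n-\sqrt n$.
\end{proof}

Let $\mu$ be ergodic. By (\ref{eq: densities}) and the mean ergodic theorem,
\begin{equation} \label{eq: ergodic limits}
   \frac{\alpha_n}{\ell^d}\to\dim_\mu\ker L,\qquad\frac{1}{\ell^d}\int_Q\kappa^*dx\to\dim_\mu\ker L^*\qquad\text{in }L^1(\mu_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theorem: kernel}]
The right-hand side is the integral of a fixed function against $\mu_0$.
By Theorem \ref{theorem: Tsukamoto} (1) we may therefore assume that $\mu$ is ergodic.
Choose $K$ such that $g$ and all elements of $\M$ are $K$-bounded.
Let $b>\dim_\mu\ker L$ and $\delta>0$.
By (\ref{eq: ergodic limits}), the measure of $\M_n=\{\alpha_n\leq b\ell^d\}$ tends to one.
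Proposition \ref{proposition: counting} (1) and Lemma \ref{lemma: conclusion} give $\urdim(\mu)\leq b+\delta$.
Let $b\downarrow\dim_\mu\ker L$ and $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: index}]
Almost every $g$ satisfies the conclusion of Proposition \ref{proposition: counting} (2) simultaneously for all natural numbers $K$
and all rational $b$ and $\delta>0$. Fix such a $g$.
Let $\X$ be a moduli space and $\mu$ an ergodic measure of positive entropy on it.
Choose $K$ such that $g$ and all elements of $\M$ are $K$-bounded.
Since $\kappa^*$ is bounded, Proposition \ref{proposition: separation} and (\ref{eq: ergodic limits}) show that
\[ \frac{\alpha_n-\beta_n}{\ell^d}\to\ind(\mu)\qquad\text{in }L^1(\mu_0). \]
For rational $b>\ind(\mu)$, the measure of $\M_n=\{\alpha_n-\beta_n\leq b\ell^d\}$ therefore tends to one.
Lemma \ref{lemma: conclusion} gives $0\leq\urdim(\mu)\leq b+\delta$ for every rational $\delta>0$.
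Let $b\downarrow\ind(\mu)$ and $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{corollary: mean dimension} and \ref{corollary: geometry}]
By Theorem \ref{theorem: index} and Lemma \ref{lemma: zero entropy}, every ergodic $\nu$ satisfies $\urdim(\nu)\leq\max(0,\ind(\nu))$.
Parts (1) and (2) of Corollary \ref{corollary: mean dimension} now follow from Theorem \ref{theorem: Tsukamoto}.
In the situation of part (3), Theorem \ref{theorem: index} shows that every ergodic measure has zero entropy,
and we apply the variational principle for topological entropy.

The linearization of the Cauchy--Riemann equation is a Cauchy--Riemann operator on $u^*TN$ up to terms of order zero.
So Corollary \ref{corollary: geometry} (1) follows from Theorem \ref{theorem: index} and (I2).
The linearization of $\tau(u)=\Pi g(x,u)$ is the Jacobi operator up to terms of order zero.
The Jacobi operator is formally self-adjoint, so the index vanishes by (I1).
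Corollary \ref{corollary: geometry} (2) then follows from Corollary \ref{corollary: mean dimension}.
\end{proof}

\section{An exact formula: Proof of Theorem \ref{theorem: formula}}

In this section we prove the lower bound needed for Theorem \ref{theorem: formula}.
It holds for every $g$ and comes from a fixed point argument on large tori.

By elliptic regularity, the solutions with $\sup|u|\leq K$ are bounded in every $C^j$.
So $\X_K$ is a moduli space whenever it is nonempty.
Applying $D^*$ to the equation shows that $P(u)=Du-f(x,u)$ is of Laplace--Dirac type.
By (I3), every invariant measure has index $\ind D$.
Thus Theorem \ref{theorem: Tsukamoto} (2) and Corollary \ref{corollary: mean dimension} (1) give, for almost every $g$,
\begin{equation} \label{eq: upper bound}
   \mdim(\X_K)\leq\sup_\mu\lrdim(\mu)\leq\sup_\mu\urdim(\mu)\leq\max(0,\ind D).
\end{equation}

From now on $\ell$ is an arbitrary natural number, and we work on the torus $\TT_\ell=\RR^d/\ell\ZZ^d$.
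The constants may depend on $D$, $f$ and $g$, but not on $\ell$.
By cutting off a periodic section over larger and larger cubes, we see that $\norm{D^*\psi}\geq c\norm{\psi}$ also holds on $\TT_\ell$.
Hence $D$ is surjective on $\TT_\ell$, with right inverse $\mathcal{G}=D^*(DD^*)^{-1}$.
The index is multiplicative under finite coverings, so the kernel $\mathcal{H}_\ell$ of $D$ on $\TT_\ell$ satisfies
\[ \dim\mathcal{H}_\ell=\ell^d\ind D. \]
In particular $\ind D\geq0$.

\begin{lemma} \label{lemma: right inverse}
For every continuous section $\varphi$ of $F$ over $\TT_\ell$ we have $\norm{\mathcal{G}\varphi}_{C^{0,1/2}}\leq C\norm{\varphi}_{C^0}$.
\end{lemma}

\begin{proof}
We use an exponential weight, as in Combes--Thomas \cite{CT}.
Let $DD^*\psi=\varphi$. Fix $x_0\in\TT_\ell$ and put $\omega(x)=\exp\left(-\frac c4\operatorname{dist}(x,x_0)\right)$. Then
\[ c\norm{\omega\psi}\leq\norm{D^*(\omega\psi)}\leq\norm{\omega D^*\psi}+\frac c4\norm{\omega\psi}, \]
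so $\norm{\omega\psi}\leq\frac{4}{3c}\norm{\omega D^*\psi}$. Moreover
\[ \langle\omega\varphi,\omega\psi\rangle=\langle D^*\psi,D^*(\omega^2\psi)\rangle
   \geq\norm{\omega D^*\psi}^2-\frac c2\norm{\omega D^*\psi}\norm{\omega\psi}\geq\frac13\norm{\omega D^*\psi}^2. \]
Hence $\norm{\omega\,\mathcal{G}\varphi}\leq\frac4c\norm{\omega\varphi}\leq C\norm{\varphi}_{C^0}$.
This bounds the $L^2$-norm of $\mathcal{G}\varphi$ on every unit ball.
Since $D\mathcal{G}\varphi=\varphi$, the interior $L^p$-estimates and the Sobolev embedding give the claim.
\end{proof}

\begin{proposition} \label{proposition: lower bound}
For every $g$ and all large $K$, the space $\X_K$ is nonempty and $\mdim(\X_K)\geq\ind D$.
\end{proposition}

\begin{proof}
Write $\mathcal{N}(u)=f(x,u)+\Pi g(x,u)$, and let $C_0$ be a bound for $|\mathcal{N}|$.
Let $B$ be the closed unit ball of $\mathcal{H}_\ell$ in the $C^0$-norm.
Let $\mathcal{C}$ be the $C^0$-closure of $\{\mathcal{G}\varphi\mid\norm{\varphi}_{C^0}\leq C_0\}$.
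By Lemma \ref{lemma: right inverse}, $\mathcal{C}$ is compact and convex, and it is bounded independently of $\ell$.
Consider the compact set
\[ \mathcal{Y}=\left\{(h,w)\in B\times\mathcal{C}\mid w=\mathcal{G}\mathcal{N}(h+w)\right\}. \]
It is nonempty by the Schauder fixed point theorem.
For $(h,w)\in\mathcal{Y}$, the section $u=h+w$ is an $\ell\ZZ^d$-periodic solution of $Du=\mathcal{N}(u)$.
It satisfies $\sup|u|\leq K_0$ for some $K_0$ independent of $\ell$.
So for $K\geq K_0$ we get a continuous map $\mathcal{Y}\to\X_K$.
We have $h=u-\mathcal{G}\mathcal{N}(u)$, and $\mathcal{N}$ is Lipschitz on bounded sets.
Hence any two points of $\mathcal{Y}$ satisfy
\begin{equation} \label{eq: Lipschitz}
   \norm{h-h'}_{C^0}\leq C_1\norm{u-u'}_{C^0}\leq C_1\dd_\ell(\tilde u,\tilde u')
\end{equation}
with $C_1$ independent of $\ell$.

Put $\varepsilon=1/(2C_1)$, and suppose that $\widim_\varepsilon(\X_K,\dd_\ell)<\dim\mathcal{H}_\ell$.
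By (\ref{eq: Lipschitz}), $\mathcal{Y}$ has a finite open cover of multiplicity at most $\dim\mathcal{H}_\ell$ such that
$h$ varies by at most $1/2$ on each member.
Choose one value of $h$ on each member, and average these values with a subordinate partition of unity.
We get a continuous map $h^\sharp\colon\mathcal{Y}\to\mathcal{H}_\ell$ with $\lVert h-h^\sharp(h,w)\rVert_{C^0}\leq1/2$.
Its image lies in a finite union of proper affine subspaces.
So there is $h_0\in\frac12B$ outside the image.

By the Tietze theorem, $h-h^\sharp$ extends to a continuous map $e\colon B\times\mathcal{C}\to\frac12B$. The map
\[ (h,w)\mapsto\left(h_0+e(h,w),\ \mathcal{G}\mathcal{N}(h+w)\right) \]
sends $B\times\mathcal{C}$ continuously into itself. By the Schauder theorem it has a fixed point.
This point belongs to $\mathcal{Y}$ and satisfies $h^\sharp(h,w)=h_0$, which is a contradiction.

Therefore $\widim_\varepsilon(\X_K,\dd_\ell)\geq\ell^d\ind D$ for all $\ell$, with $\varepsilon$ independent of $\ell$.
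This gives $\mdim(\X_K)\geq\ind D$.
\end{proof}

Proposition \ref{proposition: lower bound} and (\ref{eq: upper bound}) together prove Theorem \ref{theorem: formula}.

\end{document}
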